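\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[One Passive Observation at a Single Point]{Determining Riemannian Manifolds From One Passive Observation of a Nonlinear Wave at a Single Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed Riemannian manifold is determined by the values at one point of one unknown solution of a damped semilinear wave equation. No sources are used and no part of the manifold is known. The result holds for generic initial data, almost every observation point, and all but countably many values of the mass. It covers every metric when the nonlinearity is a generic smooth function, and every metric with simple spectrum when the nonlinearity is cubic.
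\end{abstract}

\maketitle

\section{Introduction}

Kurylev, Lassas and Uhlmann \cite{KLU} showed that the interaction of nonlinear waves can be used to recover a Lorentzian manifold, up to a conformal factor, from sources and receivers which fill an open set. See \cite{LUW, FLO} for further developments. Tzou \cite{Tzou} asked how much of this data is needed, pointing out that in seismology and astronomy there is often just one receiver. He proved that one receiver suffices for the cubic wave equation on a Riemannian three-manifold. Nursultanov, Oksanen and Tzou \cite{NOT} then treated globally hyperbolic spacetimes.

These single receiver theorems still use infinitely many experiments, with sources chosen at will in a known open set. A seismometer or a telescope does not choose its sources. There are uniqueness theorems for linear equations with uncontrolled sources or unknown initial data \cite{HLOS, FK}, but they use an open set of receivers. If we give up both open sets, all that remains is one real function of time: the sound of an unknown body, struck once in an unknown way. Whether this determines the body is a form of Kac's question \cite{Kac}. For linear waves the answer is no, because of isospectral manifolds \cite{Milnor, Sunada, GWW}.

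We show that for nonlinear waves the answer is yes. One recording determines the dimension, the topology and the metric, as well as the position of the receiver and the wave itself.

Throughout, a \emph{manifold} $(M,g)$ is a compact connected smooth Riemannian manifold of dimension $n\geq1$. If $n\leq3$ it may have a boundary, on which we impose the Neumann condition. Fix $\gamma>0$, $m>\gamma^2$ and a real $F\in C^\infty(\R)$ with $F(0)=F'(0)=0$, and consider
\begin{equation}\label{wave}
\partial_t^2u+2\gamma\partial_tu-\Delta_gu+mu+F(u)=0\quad\text{in }[0,\infty)\times M .
\end{equation}
A \emph{ringdown} is a real solution which tends to zero as $t\to\infty$, in the Sobolev norm of Section \ref{basic}. All small initial data produce ringdowns.

Let $0=\lambda_0<\lambda_1<\cdots$ be the distinct eigenvalues of $-\Delta_g$, let $E_l$ be the complex eigenspaces, and let $\Pi_l$ be the orthogonal projections onto them. Put
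\[
\omega_l=(\lambda_l+m-\gamma^2)^{1/2},\qquad \sigma_l=-\gamma+i\omega_l .
\]
Every ringdown has \emph{amplitudes} $a_l\in E_l$, defined by
\begin{equation}\label{amplitudes}
u(t)=2\re\sum_{l\geq0}e^{\sigma_lt}a_l+O(e^{-2\gamma t}).
\end{equation}
We call $u$ \emph{audible at} $p\in M$ if $a_l(p)\neq0$ for all $l$. We call $u$ \emph{rich} if, for all $l,J\geq1$, the space $E_l$ is spanned by the functions $\Pi_l(a_{j_1}\cdots a_{j_r})$ with $r\geq1$ and $j_1,\dots,j_r>J$. On every manifold, and for almost every $p$, a residual set of small initial data has both properties (Proposition \ref{generic}).

Write $f_k=F^{(k)}(0)/k!$ and $T_k=2+\max_{j<k}|f_j|$. Let $\mathcal F$ be the set of nonlinearities such that, for infinitely many $N$,
\begin{equation}\label{growth}
|f_k|>T_k^{\,k^3}\quad\text{for all } N\leq k\leq N^2 .
\end{equation}
This set is residual in the $C^\infty$ topology (Proposition \ref{generic}). Our first theorem makes no assumption on the metrics.

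\begin{theorem}\label{main}
Let $F\in\mathcal F$, let $\gamma>0$, and let $(M,g)$ be a manifold. There is a countable set $\N$, depending only on $\gamma$ and the numbers $\lambda_l$, such that the following holds for all $m\in(\gamma^2,\infty)\setminus\N$.

Let $(M',g')$ be any manifold. Let $u$ and $u'$ be rich ringdowns of \eqref{wave} on $M$ and $M'$, audible at $p\in M$ and $p'\in M'$ respectively. If
\begin{equation}\label{same}
u(t,p)=u'(t,p')\quad\text{for all large }t,
\end{equation}
then there is an isometry $\Phi:(M',g')\to(M,g)$ with $\Phi(p')=p$ and $u'(t)=u(t)\circ\Phi$ for all $t\geq0$.
\end{theorem}

The second theorem treats the nonlinearity of \cite{Tzou}. Recall that the spectrum is simple for generic metrics on closed manifolds of dimension at least two \cite{Uhlenbeck}.

\begin{theorem}\label{cubic}
Let $F(u)=u^3$, let $\gamma>0$, and let $(M,g)$ be a manifold with simple spectrum. There is a countable set $\N$, depending only on $\gamma$ and the numbers $\lambda_l$, such that the following holds for all $m\in(\gamma^2,\infty)\setminus\N$.

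Let $(M',g')$ be any manifold with simple spectrum, and let $u$, $u'$ be ringdowns on $M$, $M'$ which are audible at $p$, $p'$. Then \eqref{same} implies the conclusion of Theorem \ref{main}.
\end{theorem}

When there is a boundary, an isometry means a homeomorphism which is a Riemannian isometry of the interiors. Neither $\mathcal F$ nor $\N$ depends on the second manifold. We know of no earlier theorem which recovers a general Riemannian manifold from a passive recording at one point.

\begin{remark}
The nonlinearity is essential. Milnor's flat tori \cite{Milnor} are isospectral and homogeneous, so there are orthogonal maps $E_l\to E_l'$ which preserve evaluation at the base points. For $F=0$ they give a homeomorphism between the spaces of initial data which preserves the recordings. Hence there are rich, audible ringdowns satisfying \eqref{same} on these two non-isometric tori. Some condition on both ringdowns is also needed for every $F$, since a solution can be pulled back to a covering or to a product.
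\end{remark}

\begin{remark}
Unlike the theorem of \cite{Tzou}, ours need compactness, damping and an infinite recording, and they give no stability estimate. We do not settle the Dirichlet condition, or the cubic equation with multiple eigenvalues. The elements of $\mathcal F$ are not analytic. Remark \ref{analytic} gives a weaker version of Theorem \ref{main} for analytic $F$.
\end{remark}

Here is the idea of the proof. A nonlinear body emits combination tones, with frequencies $\pm\omega_{l_1}\pm\dots\pm\omega_{l_N}$ and decay rate $N\gamma$. They can be read off from the recording, and this replaces the multiple linearization of \cite{KLU, Tzou}. From them we recover the integrals of triple products of eigenfunctions, which determine the manifold.

There are two difficulties. The first is that the amplitude of a tone is a sum over all eigenspaces, weighted by a resolvent at a frequency which we cannot choose. We vary that frequency by using the constant eigenfunction. Repeated interaction with the constant mode shifts the frequency along an arithmetic progression and leaves the spatial profile unchanged. A theorem of M\"untz type then separates the eigenspaces. This proves Theorem \ref{cubic}.

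The second difficulty is that a ringdown excites only one complex vector in each eigenspace. To reach the others, we continue the data analytically in the \emph{number} of interacting waves. At a suitable complex value of this number the forced wave has a pole, and the residue is a free wave with the new amplitude $\Pi_l(a_{j_1}\cdots a_{j_r})$. In this way the recording determines the outcome of experiments which were never performed.

The long time expansion we use is of the type introduced by Foias and Saut \cite{FS} for the Navier--Stokes equations. That triple products complete the spectrum to a full invariant is known, see \cite{CdJ, Schaefer}; we include a proof. The suggestion that nonlinear interactions supply the information missing from the spectrum appears in the physics literature \cite{Kempf}, where the interaction coefficients are regarded as given. The new step here is to extract them from a single recording.

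\section{Preliminaries}

\subsection{Basic Definitions}\label{basic}

Integrals and $L^2$ norms are taken with respect to the volume measure normalized to have mass one. Thus $\Pi_0f=\int f$. Objects on $M'$ carry a prime.

Let $\Omega=(m-\gamma^2-\Delta)^{1/2}$ and $s=\max(2,\lfloor n/2\rfloor+1)$, and let $H^r$ be the domain of $\Omega^r$. Then $H^s$ is the usual Sobolev space, with the Neumann condition if there is a boundary (in which case $s=2$). It is a Banach algebra, densely embedded in $C(M)$. Composition with a smooth function is Lipschitz on bounded sets of real functions in $H^s$. For a ringdown we require that $(u,\partial_tu)$ be continuous with values in $H^s\times H^{s-1}$ and tend to zero there.

Set
\[
P(z)=z^2+2\gamma z+m,\qquad R(z)=(P(z)-\Delta)^{-1}=\sum_l\frac{\Pi_l}{(z-\sigma_l)(z-\bar\sigma_l)} .
\]
As an operator on $H^s$, $R(z)$ is meromorphic. Its poles $\sigma_l,\bar\sigma_l$ are simple and lie on the line $\re z=-\gamma$. The residue at $\sigma_l$ is $\Pi_l/(2i\omega_l)$, and
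\begin{equation}\label{Rbound}
\|R(z)\|\leq\gamma^{-2}\quad\text{for }\re z\leq-2\gamma .
\end{equation}

\begin{lemma}\label{independent}
For $m$ outside a countable set $\N_0$, which depends only on $\gamma$ and the $\lambda_l$, the numbers $\omega_0,\omega_1,\dots$ are linearly independent over $\mathbb Q$.
\end{lemma}

\begin{proof}
Consider a nontrivial finite combination $\sum_l\alpha_l\omega_l$ with integer coefficients, and let $l$ be the first index with $\alpha_l\neq0$. The combination is analytic in $m>\gamma^2-\lambda_l$, and its derivative blows up at the left endpoint. So it has countably many zeros. There are countably many such combinations.
\end{proof}

\subsection{Long Time Behaviour of Solutions}

Define
\[
\K h(t)=\int_0^\infty e^{\gamma\tau}\Omega^{-1}\sin(\tau\Omega)\,h(t+\tau)\,d\tau .
\]
For $N\geq2$ this operator is bounded in the norm $\sup_{t\geq0}e^{N\gamma t}\|h(t)\|_{H^s}$. Moreover $\K(e^{zt}f)=e^{zt}R(z)f$ when $\re z<-\gamma$.

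\begin{lemma}\label{expansion}
i) Small initial data produce ringdowns. Every ringdown satisfies \eqref{amplitudes} for some $a=\sum_la_l\in H^s$, and is determined by $a$. The map from initial data to $a$ is a homeomorphism between neighbourhoods of zero.\\
ii) Put $u_1=2\re\sum_le^{\sigma_lt}a_l$ and, for $N\geq2$,
\begin{equation}\label{recursion}
u_N=-\K\sum_{k=2}^Nf_k\sum_{N_1+\dots+N_k=N}u_{N_1}\cdots u_{N_k}.
\end{equation}
Then $e^{N\gamma t}u_N(t)$ is almost periodic with values in $H^s$, and
$u=u_1+\dots+u_N+O(e^{-(N+1)\gamma t})$ in $H^s$.
\end{lemma}

\begin{proof}
i) Let $\xi(t)=\frac12e^{t(\gamma-i\Omega)}\big(u-i\Omega^{-1}(\partial_tu+\gamma u)\big)$. Then $u=2\re(e^{t(-\gamma+i\Omega)}\xi)$, and \eqref{wave} becomes
\[
\partial_t\xi=\tfrac i2\,e^{t(\gamma-i\Omega)}\Omega^{-1}F(u).
\]
The right side vanishes at $\xi=0$. Since $F$ vanishes to second order, its Lipschitz constant on the ball $\|\xi\|_{H^s}\leq\delta\leq1$ is at most $C\delta e^{-\gamma t}$. So for small $\xi(0)$ the solution is global and $\xi(t)=a+O(e^{-\gamma t})$ for some $a$. Near zero, the map $\xi(0)\mapsto a$ differs from the identity by a map with Lipschitz constant at most $1/2$, so it is a homeomorphism onto a neighbourhood of zero. An arbitrary ringdown is small after a time translation. Thus $a$ exists and determines $u$ for large $t$, and then for all $t\geq0$ by backward uniqueness.

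ii) Integrating the equation for $\xi$ from infinity gives $u=u_1-\K F(u)$. The expansion follows by induction from Taylor's formula. If we truncate $a$ to finitely many eigenspaces, then $e^{N\gamma t}u_N$ becomes a trigonometric polynomial. These polynomials converge uniformly as the truncation is removed, because $u_N$ is a bounded $N$-linear expression in $u_1$.
\end{proof}

\subsection{Genericity of the Hypotheses}

\begin{proposition}\label{generic}
i) The set $\mathcal F$ is residual in $\{F\in C^\infty(\R)\mid F(0)=F'(0)=0\}$.\\
ii) Let $(M,g)$, $\gamma$, $m$ and $F$ be arbitrary. For almost every $p\in M$, the initial data whose ringdown is rich and audible at $p$ are residual in a neighbourhood of zero.
\end{proposition}

\begin{proof}
i) For fixed $N$, condition \eqref{growth} is open. Let $\chi\in C_c^\infty(\R)$ equal one near zero. Adding $\chi(u/\delta)\sum_{k=N}^{N^2}c_ku^k$ to $F$ changes $f_N,\dots,f_{N^2}$ at will, and this function tends to zero in $C^{N-1}$ as $\delta\to0$. So for each $N_0$, the functions satisfying \eqref{growth} for some $N\geq N_0$ form a dense open set.

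ii) By Lemma \ref{expansion} we may work with $a\in H^s$. Nodal sets have measure zero, so for almost every $p$ each condition $a_l(p)\neq0$ is open and dense.

Fix $l,J\geq1$. We claim that there are real $a_j\in E_j$, $j>J$, which separate the points of $M$. Any two points $x\neq y$ are separated by infinitely many $E_j$, since otherwise the measure $\delta_x-\delta_y$ would be a finite sum of eigenfunctions. So there are $2n+1$ indices $j>J$ and a neighbourhood $O\subset M\times M$ of $(x,y)$ such that each of these $E_j$ separates every pair in $O$. Let $d$ be the sum of their dimensions. The pairs $(\tilde x,\tilde y)\in O$, together with real $a_j$ such that $a_j(\tilde x)=a_j(\tilde y)$ for these $2n+1$ indices, form a manifold of dimension $d-1$. Its projection to the $a_j$ has measure zero. Countably many sets $O$ cover the complement of the diagonal. Hence independent Gaussian $a_j$ separate points almost surely, which proves the claim.

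By the Stone--Weierstrass theorem, polynomials in such $a_j$ are dense in $C(M)$. So the projections of finitely many nonconstant monomials form a basis of $E_l$. The determinant of these projections is therefore a nonzero polynomial in finitely many of the $a_j$, and it is nonzero on a dense open subset of $H^s$. Now intersect over $l$ and $J$.
\end{proof}

\subsection{A Uniqueness Lemma}

The following is a variant of the classical theorems of M\"untz and Carlson.

\begin{lemma}\label{muntz}
Let $h$ be holomorphic near the half-plane $\re z\leq-2\gamma$ and polynomially bounded on it, and let $\mu\in i\R$. Suppose that for infinitely many $N$,
\[
|h(\mu+k\sigma_0)|\leq e^{-k^2}\quad\text{for all odd }k\in[N,N^2].
\]
Then $h$ vanishes on the half-plane.
\end{lemma}

\begin{proof}
Choose an integer $q\geq0$ such that $G(z)=(1+z)^{-q}h(\mu-2\gamma-z)$ is $O((1+|z|)^{-2})$ in $\re z\geq0$. Put $z_k=-k\sigma_0-2\gamma$ and
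\[
B_N(z)=\prod_k\frac{z-z_k}{z+\bar z_k},
\]
where $k$ runs over the odd integers in $[N,N^2]$. We have $|z_k+\bar z_j|^2=|z_k-z_j|^2+4\re z_k\re z_j$, so $|z_k+\bar z_j|/|z_k-z_j|\leq(k+j)/|k-j|$. Since $N^2\leq k^2$,
\[
\frac1{|B_N'(z_k)|}\leq2\gamma k\prod_{1\leq j\leq k^2,\ j\neq k}\frac{k+j}{|k-j|}
\leq2\gamma k\,\frac{(k^2+k)!}{(k^2-k)!}\leq2\gamma k(2k^2)^{2k}.
\]
Fix $z$ with $\re z>0$. As $|B_N|=1$ on $i\R$, the residue theorem gives, for large $N$,
\[
\Big|\frac{G(z)}{B_N(z)}\Big|\leq\frac1{2\pi}\int_\R\frac{|G(iy)|}{|z-iy|}\,dy+\sum_k\frac{|G(z_k)|}{|B_N'(z_k)||z-z_k|}.
\]
The right side is bounded along the given sequence of $N$. On the other hand,
\[
|B_N(z)|^2=\prod_k\Big(1-\frac{4\re z\re z_k}{|z+\bar z_k|^2}\Big)\leq\exp\Big(-c\sum_k\frac1k\Big)\to0 .
\]
So $G(z)=0$.
\end{proof}

\section{Analysis of Combination Tones}

From now on $u$ and $u'$ are audible ringdowns satisfying \eqref{same}, and $m$ lies outside the set $\N_0$ associated with $M$.

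\subsection{Separating the Tones}

An almost periodic function which tends to zero vanishes. So Lemma \ref{expansion} gives, by induction,
\begin{equation}\label{orders}
u_N(t,p)=u_N'(t,p')\quad\text{for all }N\geq1 .
\end{equation}
The case $N=1$ and audibility show that $M$ and $M'$ have the same distinct eigenvalues, and that
\begin{equation}\label{first}
a_l(p)=a_l'(p')\quad\text{for all }l .
\end{equation}
In particular $a_0=a_0'$ is a nonzero constant.

We organize the higher orders with formal power series. A \emph{list} is a finite family of triples $(e_i,e_i',\rho_i)$, $i\in I$, where
\[
e_i\in E_{l_i},\qquad e_i'\in E_{l_i}',\qquad\rho_i\in\{\sigma_{l_i},\bar\sigma_{l_i}\},\qquad l_i\geq1 .
\]
We call the $l_i$ the \emph{levels} of the list. They need not be distinct. The list is \emph{positive} if $\rho_i=\sigma_{l_i}$ for all $i$.

Introduce commuting variables $X$ and $\eps_i$, $i\in I$, with $\eps_i^2=0$. Let $D$ be the derivation with
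\[
DX=\sigma_0X,\qquad D\eps_i=\mu_i\eps_i,\qquad\mu_i:=\rho_i-\sigma_0 .
\]
The $\mu_i$ are purely imaginary. For $A\subset I$ write $\eps_A=\prod_{i\in A}\eps_i$, $e_A=\prod_{i\in A}e_i$ and $\mu_A=\sum_{i\in A}\mu_i$. There is a unique formal series $w=\sum_{A,d}w_{A,d}\,\eps_AX^d$ with coefficients in $H^s$ such that
\begin{equation}\label{formal}
(P(D)-\Delta)w+\sum_{k\geq2}f_kw^k=0,\qquad w=X\Big(1+\sum_{i\in I}\eps_ie_i\Big)+O(X^2).
\end{equation}
Indeed, for $d\geq2$ the coefficient $w_{A,d}$ is obtained by applying $R(\mu_A+d\sigma_0)$ to a polynomial in the coefficients of lower degree. Define $w'$ on $M'$ in the same way from the $e_i'$. We say that the list is \emph{matched} if $w(p)=w'(p')$ coefficient by coefficient. Setting some $\eps_i$ to zero shows that a sublist of a matched list is matched.

\begin{lemma}\label{initial}
For each $l\geq1$ choose one of the two triples $(a_l,a_l',\sigma_l)$ and $(\bar a_l,\bar a_l',\bar\sigma_l)$. Every list made of the chosen triples, with repetitions allowed, is matched.
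\end{lemma}

\begin{proof}
Denote the chosen triples by $(c_l,c_l',\tau_l)$, and put $c_0=1$, $\tau_0=\sigma_0$. Take variables $y_l$ with $Dy_l=\tau_ly_l$, where $l$ runs over $0$ and the levels of the list. Let $W=\sum_\alpha W_\alpha y^\alpha$ be the formal solution of the differential equation in \eqref{formal} with no constant term and with linear part $\sum_ly_lc_l$.

Fix $\alpha$ and let $N=|\alpha|$. Consider a product of $N$ factors of the form $e^{\sigma_lt}$ or $e^{\bar\sigma_lt}$ which equals $e^{(\alpha\cdot\tau)t}$. By Lemma \ref{independent}, the number of factors $e^{\tau_lt}$ exceeds the number of factors $e^{\bar\tau_lt}$ by $\alpha_l$. There are only $N$ factors, so the product consists of exactly $\alpha_l$ factors $e^{\tau_lt}$ for each $l$. The recursion for $W$ is the same as \eqref{recursion}. Hence the coefficient of $e^{(\alpha\cdot\tau)t}$ in $u_N$ is $a_0^{\alpha_0}W_\alpha$. This holds for all long enough truncations of $a$, and therefore also for the Fourier coefficient of the almost periodic limit.

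Now \eqref{orders} and $a_0=a_0'\neq0$ give $W(p)=W'(p')$. The substitution $y_0=X$, $y_l=X\sum_{i:\,l_i=l}\eps_i$ commutes with $D$ and turns $W$ into $w$.
\end{proof}

\subsection{Cubic Interaction With the Constant Mode}

In this subsection $F(u)=u^3$. The series $U=\sum_dw_{\emptyset,d}X^d$ has constant coefficients and is the same on both manifolds. With $\vartheta=X\partial_X$, it solves $P(\sigma_0\vartheta)U+U^3=0$. For $\mu\in i\R$ consider the operator
\[
\mathcal L_\mu=P(\mu+\sigma_0\vartheta)+3U^2\quad\text{on }X\C[[X]] .
\]
It is triangular, with diagonal entries $P(\mu+k\sigma_0)$, $k\geq1$. These are distinct, because $P(z)=P(\tilde z)$ only if $z=\tilde z$ or $z+\tilde z=-2\gamma$. So there are unique series $j_{\mu,k}=X^k+O(X^{k+1})$ with
\[
\mathcal L_\mu j_{\mu,k}=P(\mu+k\sigma_0)j_{\mu,k},
\]
and every element of $X\C[[X]]$ has a unique expansion in them.

Given levels $l_1,l_2\geq1$, put $\mu_i=\sigma_{l_i}-\sigma_0$ and $\mu=\mu_1+\mu_2$. Define numbers $b_k$ by
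\begin{equation}\label{bk}
U\,j_{\mu_1,1}\,j_{\mu_2,1}=\sum_{k\geq3}b_k\,j_{\mu,k}.
\end{equation}
They depend only on $\gamma$, $m$, $\lambda_{l_1}$ and $\lambda_{l_2}$.

\begin{lemma}\label{nonzero}
There is an integer $k_0$ and a countable set $\N_1$, depending only on $\gamma$ and the $\lambda_l$, such that if $m\notin\N_1$, then $b_k\neq0$ for all $l_1,l_2\geq1$ and all odd $k\geq k_0$.
\end{lemma}

\begin{proof}
Each $b_k$ is real analytic in $m>\gamma^2$. It suffices to show that it is not identically zero, and we do this by letting $m\to\infty$. Then $P(\mu+k\sigma_0)/m\to1-k^2$, and the same holds with $\mu_i$ or $0$ in place of $\mu$. The recursions show that, coefficient by coefficient,
\[
m^{-1/2}U(\sqrt m\,Y)\to V(Y),\qquad m^{-k/2}j_{\mu,k}(\sqrt m\,Y)\to J_k(Y),\qquad m^{-1/2}j_{\mu_i,1}(\sqrt m\,Y)\to J_1(Y).
\]
Here $V=Y+\cdots$ and $J_k=Y^k+\cdots$ solve, with $\vartheta=Y\partial_Y$,
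\[
\vartheta^2V=V+V^3,\qquad(\vartheta^2-3V^2)J_k=k^2J_k .
\]
Therefore $m^{(k-3)/2}b_k\to\beta_k$, where $VJ_1^2=\sum_k\beta_kJ_k$.

Put $Y=\sqrt8\,e^\tau$, so that $\vartheta=\partial_\tau$. Then
\[
V=\frac Y{1-Y^2/8}=-\frac{\sqrt2}{\sinh\tau},\qquad J_1=\vartheta V,\qquad VJ_1^2=-2\sqrt2\,\frac{\cosh^2\tau}{\sinh^5\tau}.
\]
Direct substitution shows that
\[
h_k=e^{-k\tau}(k^2-1+3k\coth\tau+3\coth^2\tau)
\]
solves $(\vartheta^2-3V^2)h_k=k^2h_k$. For $k\geq3$ its Laurent series in $Y$ begins with a nonzero multiple of $Y^{-k}$, since the bracket tends to $(k-1)(k-2)$ as $Y\to0$. We have
\[
(r^2-k^2)J_rh_k=\vartheta(h_k\vartheta J_r-J_r\vartheta h_k).
\]
So the constant term of $J_rh_k$ vanishes for $r\neq k$, while it is nonzero for $r=k$. Thus $\beta_k$ is a nonzero multiple of the constant term of $Q_k=h_k\cosh^2\tau/\sinh^5\tau$.

For odd $k$, $Q_k$ is a rational function of $\zeta=e^{2\tau}$. It vanishes at infinity and has poles only at $\zeta=0$ and $\zeta=1$. Applying the residue theorem to $Q_k\,d\zeta/\zeta$, we find that its constant term at $\zeta=0$ equals $-2\operatorname{Res}_{\tau=0}Q_k$. This residue is a polynomial in $k$, with leading term
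\[
\operatorname{Res}_{\tau=0}\ \tau^{-5}e^{-k\tau}\Big(k^2+\frac{3k}\tau+\frac3{\tau^2}\Big)=\Big(\frac1{4!}-\frac3{5!}+\frac3{6!}\Big)k^6=\frac{k^6}{48}.
\]
Hence $\beta_k\neq0$ for all large odd $k$.
\end{proof}

\begin{proposition}\label{quadratic}
Let $F(u)=u^3$ and $m\notin\N_0\cup\N_1$. Then for all $i,j,l\geq0$,
\[
\Pi_l(a_ia_j)(p)=\Pi_l'(a_i'a_j')(p').
\]
\end{proposition}

\begin{proof}
If $i=0$ or $j=0$, this follows from \eqref{first}. Otherwise take the positive list with $e_1=a_i$, $e_2=a_j$, $e_1'=a_i'$, $e_2'=a_j'$. It is matched by Lemma \ref{initial}. Write $w=U+\eps_1w_1+\eps_2w_2+\eps_1\eps_2w_{12}$. For $r=1,2$, equation \eqref{formal} gives $(\mathcal L_{\mu_r}-\Delta)w_r=0$, so $w_r=j_{\mu_r,1}e_r$. It also gives $(\mathcal L_\mu-\Delta)w_{12}=-6Uw_1w_2$. By \eqref{bk},
\[
w_{12}=-6\sum_{k\geq3}b_k\,j_{\mu,k}\,R(\mu+k\sigma_0)(e_1e_2).
\]
The same formula holds on $M'$, with the same $b_k$ and $j_{\mu,k}$. By Lemma \ref{nonzero}, the meromorphic function
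\[
h(z)=[R(z)(e_1e_2)](p)-[R'(z)(e_1'e_2')](p')
\]
vanishes at $\mu+k\sigma_0$ for all large odd $k$. By \eqref{Rbound} and Lemma \ref{muntz} it vanishes identically. Now take the residue at $\sigma_l$.
\end{proof}

\subsection{Interaction of Complex Order Producing Free Waves}

In this subsection $F\in\mathcal F$. Fix a list. For $\kappa\in\C$ define $(w/X)^\kappa$ by the binomial series. Its coefficients are polynomials in $\kappa$, because $w/X-1$ lies in the ideal generated by $X$ and the $\eps_i$. Define
$v(\kappa)=\sum_{A,\,j\geq0}v_{A,j}(\kappa)\,\eps_AX^j$ by
\begin{equation}\label{variation}
\Big(P(D+\kappa\sigma_0)-\Delta+\sum_{k\geq2}kf_kw^{k-1}\Big)v(\kappa)=-(w/X)^\kappa .
\end{equation}
The sum on the left is $O(X)$. So $v_{A,j}(\kappa)$ is obtained by applying the resolvent
\begin{equation}\label{resolvent}
R(\mu_A+(\kappa+j)\sigma_0)
\end{equation}
to a polynomial in $\kappa$ plus an expression which is linear in the coefficients of lower degree in $X$. It follows that $v_{A,j}$ is meromorphic on $\C$. By \eqref{Rbound} it is holomorphic and polynomially bounded where $\re(\kappa\sigma_0)\leq-2\gamma$. In degree zero,
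\begin{equation}\label{born}
v_{A,0}(\kappa)=-\kappa(\kappa-1)\cdots(\kappa-|A|+1)\,R(\mu_A+\kappa\sigma_0)e_A .
\end{equation}
Differentiating \eqref{formal} with respect to the Taylor coefficient $f_k$, we see that
\begin{equation}\label{derivative}
\partial w/\partial f_k=X^kv(k)\quad\text{for integers }k\geq2 .
\end{equation}
Thus $v(\kappa)$ is the response to a nonlinear term $u^\kappa$ of complex order.

\begin{proposition}\label{complex}
If a list is matched, then $v(\kappa)(p)=v'(\kappa)(p')$, as an identity between series with meromorphic coefficients.
\end{proposition}

\begin{proof}
Fix $A$ and put $h_j(\kappa)=v_{A,j}(\kappa)(p)-v_{A,j}'(\kappa)(p')$. We show by induction on $j\geq0$ that $h_j=0$.

Give $f_r$ the weight $r-1$. By \eqref{formal}, $w_{A,d}$ is a polynomial in $f_2,\dots,f_d$ which is homogeneous of weight $d-1$. Let $k>j+1$ and $d=k+j$. Then $2(k-1)>d-1$, so each monomial contains at most one of $f_k,\dots,f_d$, and only to the first power. By \eqref{derivative},
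\begin{equation}\label{split}
w_{A,d}=\sum_{i=0}^jf_{d-i}\,v_{A,i}(d-i)+\mathcal R_k ,
\end{equation}
where $\mathcal R_k$ is the value of $w_{A,d}$ when all $f_r$ with $r\geq k$ are replaced by zero.

Iterating \eqref{formal} writes $\mathcal R_k$ as a sum over plane rooted trees with $d$ leaves, in which every internal vertex has at least two children. There are at most $16^d$ such trees, and each has fewer than $d$ internal vertices. Each internal vertex contributes a resolvent, bounded by \eqref{Rbound}, and a coefficient $f_r$ with $|f_r|\leq T_k$. Each leaf contributes $1+\sum_i\eps_ie_i$. Since $H^s$ is a Banach algebra, $\|\mathcal R_k\|_{H^s}\leq(CT_k)^d$ with $C$ independent of $k$. The same holds on $M'$.

Evaluate \eqref{split} at $p$ and subtract its counterpart at $p'$. The left sides cancel because the list is matched. The terms with $i<j$ cancel by the induction hypothesis. What remains is
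\begin{equation}\label{key}
f_kh_j(k)=\mathcal R_k'(p')-\mathcal R_k(p).
\end{equation}
If $N$ is large and satisfies \eqref{growth}, then for $N\leq k\leq N^2$ we get
\[
|h_j(k)|\leq(C'T_k)^{k+j}\,T_k^{-k^3}\leq e^{-k^2},
\]
using $T_k\geq2$. Lemma \ref{muntz}, applied to $z\mapsto h_j(z/\sigma_0)$ with $\mu=0$, shows that $h_j=0$.
\end{proof}

\begin{remark}\label{analytic}
This is the only place where \eqref{growth} is used, and there is an alternative. Fix $\gamma$, $m\notin\N_0$ and \emph{both} pointed manifolds, and choose bases of all eigenspaces. The values $w_{A,d}(p)$ and $w_{A,d}'(p')$ are polynomials in the $f_r$ and in the coordinates of the $e_i,e_i'$. Let $\mathbb K$ be the countable field generated by the coefficients of all these polynomials, and suppose that $f_2,f_3,\dots$ are algebraically independent over $\mathbb K$.

For a given list, let $x$ be the finite tuple of its coordinates. The transcendence degree of $x$ over $\mathbb K(f_2,\dots,f_k)$ is nonincreasing in $k$, hence eventually constant. So for large $k$, $f_k$ is transcendental over $\mathbb K(x,f_2,\dots,f_{k-1})$. This field contains $h_j(k)$ and the right side of \eqref{key}, which forces $h_j(k)=0$. Lemma \ref{muntz} applies as before. Consequently, for any given pair of pointed manifolds, Theorem \ref{main} holds for almost every entire function $F(u)=\sum_{k\geq2}\xi_ku^k/k!$ with $\xi_k$ independent and uniform in $[-1,1]$.
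\end{remark}

We draw two consequences from Proposition \ref{complex}.

\begin{lemma}\label{means}
If a list indexed by $I$ is matched, then $\int_Me_I=\int_{M'}e_I'$.
\end{lemma}

\begin{proof}
By \eqref{born}, $[R(z)e_I](p)=[R'(z)e_I'](p')$ for all $z$ off the poles. Take the residue at $\sigma_0$.
\end{proof}

\begin{proposition}\label{new}
Consider a positive matched list indexed by $I=A\sqcup B$, with $B\neq\emptyset$, such that no level of $B$ is a level of $A$. Let $l\geq1$ not be a level of $B$. Then the list obtained by replacing all the entries of $B$ with the single entry $(\Pi_le_B,\Pi_l'e_B',\sigma_l)$ is matched.
\end{proposition}

\begin{proof}
Define $\kappa_0\in\C$ by $\mu_B+\kappa_0\sigma_0=\sigma_l$. We first determine which of the resolvents \eqref{resolvent} are singular at $\kappa_0$. For $S\subset I$ and $j\geq0$, the argument at $\kappa_0$ is $\sigma_l+j\sigma_0+\mu_S-\mu_B$, which has real part $-(j+1)\gamma$. It is a pole only if $j=0$ and
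\[
\omega_l+\sum_{i\in S}(\omega_{l_i}-\omega_0)-\sum_{i\in B}(\omega_{l_i}-\omega_0)=\pm\omega_r
\]
for some $r$. The coefficient of $\omega_l$ on the left is at least one. By Lemma \ref{independent}, the right side must be $+\omega_l$, and $S$ and $B$ must have the same levels with the same multiplicities. Since $A$ and $B$ have no level in common, $S=B$.

Also, $\kappa_0$ is not real. Otherwise real parts would give $\kappa_0=1$, and imaginary parts would give $\omega_l=\omega_0+\sum_{i\in B}(\omega_{l_i}-\omega_0)$, contrary to Lemma \ref{independent}.

It follows that $v$ has at most a simple pole at $\kappa_0$. Its residue $v_*$ solves \eqref{variation} with $\kappa=\kappa_0$ and with zero on the right side. By \eqref{born},
\[
v_*=c\,\eps_B\Pi_le_B+O(X),\qquad c=-\frac{\kappa_0(\kappa_0-1)\cdots(\kappa_0-|B|+1)}{2i\omega_l\sigma_0}\neq0 .
\]
The resolvents with $j\geq1$ are regular at $\kappa_0$, so $v_*$ is determined by its term of degree zero in $X$. Let $\tilde w$ be the series \eqref{formal} for the sublist $A$. Since $\eps_Bw=\eps_B\tilde w$, we get $v_*=c\,\eps_By$, where $y$ is the unique series in $X$ and $\eps_i$, $i\in A$, such that
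\[
\Big(P(D+\sigma_l)-\Delta+\sum_{k\geq2}kf_k\tilde w^{k-1}\Big)y=0,\qquad y=\Pi_le_B+O(X).
\]
Let $\eps_*$ be the variable of the new entry, so that $D(\eps_*X)=\sigma_l\eps_*X$. The last equation says that $\tilde w+\eps_*Xy$ is the series \eqref{formal} for the new list.

The same computation holds on $M'$, with the same $\kappa_0$ and $c$. Proposition \ref{complex} gives $y(p)=y'(p')$, and we already know that $\tilde w(p)=\tilde w'(p')$.
\end{proof}

\section{Recovering Geometric Data}

In the setting of either theorem, we construct a unitary map $L:L^2(M)\to L^2(M')$ which commutes with complex conjugation and satisfies $L1=1$, $LE_l=E_l'$ and $La_l=a_l'$ for all $l$, together with
\begin{equation}\label{triple}
(Le)(p')=e(p),\qquad\int_{M'}Le_1\,Le_2\,Le_3=\int_Me_1e_2e_3
\end{equation}
for all eigenfunctions $e,e_1,e_2,e_3$. We call such a map a \emph{correspondence}.

\subsection{Simple Spectrum}

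\begin{proposition}\label{simple}
In the setting of Theorem \ref{cubic}, with $\N=\N_0\cup\N_1$, there is a correspondence.
\end{proposition}

\begin{proof}
The functions $\varphi_l=a_l/a_l(p)$ and $\varphi_l'=a_l'/a_l'(p')$ are real, span $E_l$ and $E_l'$, and take the value one at $p$ and $p'$. Put $L\varphi_l=\varphi_l'$. Then $La_l=a_l'$ by \eqref{first}. We have $\Pi_l(\varphi_i\varphi_j)=c_{ij}^l\varphi_l$ with $c_{ij}^l=\Pi_l(\varphi_i\varphi_j)(p)$. By Proposition \ref{quadratic} and \eqref{first}, these numbers are the same on $M'$. Now $\int\varphi_i^2=c_{ii}^0$, so $L$ is unitary. Finally $\int\varphi_i\varphi_j\varphi_l=c_{ij}^lc_{ll}^0$, which gives \eqref{triple}.
\end{proof}

\subsection{Arbitrary Spectrum}

\begin{proposition}\label{multiple}
In the setting of Theorem \ref{main}, with $\N=\N_0$, there is a correspondence.
\end{proposition}

\begin{proof}
By a monomial we mean a product $Q=a_{j_1}\cdots a_{j_r}$ with $r\geq1$. Its levels are $j_1,\dots,j_r$, and $Q'$ denotes $a_{j_1}'\cdots a_{j_r}'$.

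Let $l_1,\dots,l_q\geq1$. Let $Q_1,\dots,Q_q$ be monomials whose sets of levels are pairwise disjoint and lie above all the $l_i$. The positive list of all their factors is matched by Lemma \ref{initial}. Applying Proposition \ref{new} once for each $Q_i$, we find that the list of the triples $(\Pi_{l_i}Q_i,\Pi_{l_i}'Q_i',\sigma_{l_i})$ is matched. By Lemma \ref{means},
\begin{equation}\label{products}
\int_M\prod_{i=1}^q\Pi_{l_i}Q_i=\int_{M'}\prod_{i=1}^q\Pi_{l_i}'Q_i' .
\end{equation}
For $q=1$, the coefficient of $\eps_1X$ in the matched list gives
\begin{equation}\label{values}
(\Pi_{l_1}Q_1)(p)=(\Pi_{l_1}'Q_1')(p').
\end{equation}

\emph{Definition of $L$.} Put $L1=1$. For $l\geq1$ and monomials $Q$ with levels above $l$, put
\[
L(\Pi_lQ)=\Pi_l'Q' .
\]
To see that this is well defined, suppose that a finite sum $\sum_ic_i\Pi_lQ_i$ vanishes. By \eqref{products} with $q=2$, we have $\int(\sum_ic_i\Pi_l'Q_i')\,\Pi_l'S'=0$ for every monomial $S$ with sufficiently high levels. The functions $\Pi_l'S'$ span $E_l'$ because $u'$ is rich, and the bilinear form $\int e_1e_2$ is nondegenerate on $E_l'$. So $\sum_ic_i\Pi_l'Q_i'=0$. By symmetry and richness, $L$ is a bijection $E_l\to E_l'$.

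By richness again, any two or three eigenfunctions of positive level are linear combinations of projections of monomials whose levels lie in disjoint, arbitrarily high ranges. So \eqref{products} shows that $L$ preserves the bilinear form $\int e_1e_2$ and the trilinear form $\int e_1e_2e_3$. The cases with a constant factor reduce to those with fewer factors. Together with \eqref{values}, this proves \eqref{triple}.

Let $l\geq1$ and let $Q$ have levels above $l$. Lemmas \ref{initial} and \ref{means} give $\int a_lQ=\int a_l'Q'$ and $\int\bar a_lQ=\int\bar a_l'Q'$. Since $\int a_lQ=\int a_l\,\Pi_lQ=\int La_l\,\Pi_l'Q'$, and likewise for $\bar a_l$, we conclude that
\begin{equation}\label{conj}
La_l=a_l',\qquad L\bar a_l=\bar a_l' .
\end{equation}
For $l=0$ this follows from \eqref{first}.

\emph{$L$ is real and unitary.} Work on finite sums of eigenfunctions, and put $\bar Le=\overline{L\bar e}$. Since $L$ preserves the bilinear form, its Hermitian adjoint is $\bar L^{-1}$. So $H=\bar L^{-1}L$ is Hermitian and positive definite on each $E_l$. It preserves the trilinear form, and it fixes $1$ and every $a_j$ by \eqref{conj}. Moreover $\bar H=H^{-1}$, so $He=\nu e$ with $\nu>0$ implies $H\bar e=\nu^{-1}\bar e$.

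Let $\mathcal V\subset L^2(M)$ be the closed span of the eigenfunctions fixed by $H$. Its orthogonal complement is the closed span of the eigenfunctions $e$ with $He=\nu e$, $\nu\neq1$. For such an $e$, and for $f$ with $Hf=f$, invariance of the trilinear form gives
\[
\int a_jf\bar e=\nu^{-1}\int a_jf\bar e ,
\]
so the integral vanishes. Hence $a_j\mathcal V\subset\mathcal V$ for all $j$. As $1\in\mathcal V$, all monomials lie in $\mathcal V$. The space $\mathcal V$ is invariant under each $\Pi_l$, so richness gives $\mathcal V=L^2(M)$. Thus $H$ is the identity. This means that $L=\bar L$ and that $L$ extends to a unitary map.
\end{proof}

\subsection{Riemannian Structure From Triple Products}

The following proposition completes the proofs of Theorems \ref{main} and \ref{cubic}.

\begin{proposition}
If $L$ is a correspondence, then there is an isometry $\Phi:(M',g')\to(M,g)$ such that $Lf=f\circ\Phi$ for all $f\in C(M)$. Moreover $\Phi(p')=p$ and $u'(t)=u(t)\circ\Phi$.
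\end{proposition}

\begin{proof}
Let $\mathsf M_f$ denote multiplication by $f$. For an eigenfunction $e$, \eqref{triple} says that the bounded operators $L\mathsf M_eL^{-1}$ and $\mathsf M_{Le}$ have the same matrix elements in an eigenbasis. So they are equal. Finite sums of eigenfunctions are dense in $C(M)$ and in $C(M')$. Therefore conjugation by $L$ is an isomorphism of the $C^*$-algebras $C(M)$ and $C(M')$. By Gelfand duality there is a homeomorphism $\Phi:M'\to M$ with $L\mathsf M_fL^{-1}=\mathsf M_{f\circ\Phi}$ for all $f\in C(M)$. Applying both sides to $1$ gives $Lf=f\circ\Phi$. Eigenfunctions separate points, so the first identity in \eqref{triple} gives $\Phi(p')=p$.

By invariance of domain, $\Phi$ maps interior onto interior. The eigenfunction expansion of a smooth function supported in the interior converges in $C^1$. Hence the differentials of real eigenfunctions span the cotangent space at each interior point, and eigenfunctions provide local coordinates there. Since $\Phi$ and $\Phi^{-1}$ pull eigenfunctions back to eigenfunctions, both are smooth in the interior.

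The map $L$ intertwines the Laplacians. For real eigenfunctions $e$ and $f$, the product $ef$ is in the domain of $\Delta$, and
\[
2\langle de,df\rangle_g=\Delta(ef)-e\Delta f-f\Delta e .
\]
Therefore $\langle d(e\circ\Phi),d(f\circ\Phi)\rangle_{g'}=\langle de,df\rangle_g\circ\Phi$, and $\Phi$ is an isometry.

Finally, $u(t)\circ\Phi$ is a ringdown on $M'$ with amplitudes $La_l=a_l'$. By Lemma \ref{expansion} it coincides with $u'$.
\end{proof}

\end{document}
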